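\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{ddd}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Td}{\mathbf{Td}}
\newcommand{\ch}{\mathbf{ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}

\title{Higher $f$-invariants and index theorems of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the tertiary index theorem of Bunke and Naumann to all orders. The invariant of order $s+1$ is built from $\eta$-invariants associated with a stably complex manifold with a framed corner of codimension $s-1$. It is defined on the $s$-th step of the Adams--Novikov filtration, and its kernel is exactly the next step, at all primes. Thus $\eta$-invariants detect every non-zero element of a positive stable stem. We also prove that, for every $s$, the codimension $s-1$ cannot be lowered by using other multiplicative oriented bordism theories.
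\end{abstract}

\tableofcontents

\section{Introduction}

The index of the Dirac operator of a closed stably complex manifold equals its Todd genus. If the manifold has a framed boundary $Z$, then the Todd genus is only a rational number. Its class in $\R/\Z$ is the complex $e$-invariant of $Z$ \cite{Ad}, which Atiyah, Patodi and Singer expressed through the $\eta$-invariant of $Z$ \cite{APS}. In the terminology of \cite{BN} these are the primary and the secondary index theorem.

The tertiary index theorem of Bunke and Naumann \cite{BN} concerns a framed manifold $Z$ of even dimension $m>0$. They write $Z$ as the boundary of a stably complex manifold $N$ and twist the Dirac operator of $N$ with the bundles of the elliptic genus of some level $\ell\ge4$. The resulting series of $\eta$-invariants, with a local correction term, is taken modulo constants, integral series and modular forms. This defines a homomorphism $\eta^{an}$ on the framed bordism group $\pi^S_m$. They prove that it equals a homotopy theoretic invariant $\eta^{top}$, and that
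\begin{equation}\label{old}
\ker(\eta^{an})\subseteq F^3\pi^S_m+\{\ell\mbox{-power torsion}\}\ ,
\end{equation}
where $F^*$ is the Adams--Novikov filtration. Both invariants are versions of the $f$-invariant of Laures \cite{La99}, and so they see nothing of $F^3\pi^S_m$.

In this paper we continue the sequence of index theorems until all of $\pi^S_m$ is detected. By \cite{La00} a class lies in $F^k\pi^S_m$ if and only if it is represented by the corner $Z$ of a $(U,fr)^k$-manifold $N$. Such a manifold has $k$ boundary faces, its stable tangent bundle is a sum of complex bundles $T_1,\dots,T_k$, and $T_i$ is trivialized on the $i$-th face. Assume that $\dim N=m+k=2t-1$ is odd, and put $s=k+1$. Then $[Z]$ even lies in $F^s\pi^S_m$.

We twist the Dirac operator with a sum $\rho$ of products $\rho_1(T_1)\otimes\dots\otimes\rho_k(T_k)$, where the $\rho_i$ are virtual representations of dimension zero. On each face one factor vanishes, so the twisting extends by zero to the iterated double of $N$, which is closed. The $\eta$-invariant of this double and a transgression term give a number $\eta(N,\rho)\in\R/\Z$. Letting $\rho$ run through an explicit lattice we get an element $\eta^{an}(N)$ of a torus $U_{k,t}$. Our main result, Theorem \ref{main}, states that
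\begin{equation}\label{new}
\eta^{an}=\eta^{top}:F^s\pi^S_m\to U_{k,t}/I_{k,t}\ ,\qquad \ker(\eta^{an})=F^{s+1}\pi^S_m\ .
\end{equation}
It covers all non-zero steps of the filtration in all positive dimensions, and no prime is inverted. Moreover, every character of $F^s\pi^S_m/F^{s+1}\pi^S_m$ has the form $[Z]\mapsto\eta(N,\rho)$ for a single twisting $\rho$.

The finite group $I_{k,t}$ consists of the values on manifolds whose corner bounds. It is isomorphic to the group of boundaries in the Adams--Novikov spectral sequence, and we do not compute it in general. But it vanishes for $s\le3$, and it has no $p$-torsion for odd $p\ge s/2$. These ranges are sharp, and its exponent is bounded in terms of $s$ alone (Proposition \ref{indet}). In Section \ref{secmod} we specialize $\eta^{an}$ to a series of $\eta$-invariants in $k$ modular variables. For $k=1$ this gives back the invariant of \cite{BN} and the bound (\ref{old}).

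One would prefer a single injective invariant on $\pi^S_m$, or at least corners of bounded codimension, and one might hope to get them from other tangential structures. Section \ref{secopt} rules this out for constructions of the above shape. For every $s\ge3$ there is an element of filtration $s$ which no $K$-local invariant detects in codimension less than $s-1$, whichever multiplicative oriented structures are put on the $T_i$ (Theorem \ref{optimal}). In infinitely many dimensions no choice of $k$ and of oriented structures, multiplicative or not, yields an injective invariant on the whole stem (Corollary \ref{single}). Like the invariant of \cite{BN}, our formulas involve $N$ and are not intrinsic in $Z$.

The closest earlier work besides \cite{BN} is Bunke's theory of the universal $\eta$-invariant. In \cite{Bu1} he defines $\eta^{top}$ for an arbitrary spectrum, relates it to the $K$-based Adams filtration, and proves an index theorem for closed manifolds. In \cite{Bu2} he treats manifolds with boundary. We use his $\eta^{top}$, his description of its target and his device of doubling. For $k\le1$ the equality $\eta^{an}=\eta^{top}$ is a case of his theorems. What we add is the index theorem for $k\ge2$ with its kernel and indeterminacy, its modular form, and the optimality of the codimension. Another analytic approach to the $f$-invariant is due to von Bodecker \cite{Bo}. Characteristic numbers which detect filtration $s$ on manifolds with corners of codimension $s$, one more than here, are studied in \cite{La00} and, for the mod $2$ Adams filtration, in \cite{Li}.

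\section{Manifolds with corners and their twistings}\label{seccorn}

In this Section we recall the geometric picture of the Adams--Novikov filtration and introduce the target of our invariants.

Let $\overline{MU}$ be the cofiber of the unit $S\to MU$, and put $M_k:=\overline{MU}^{\wedge k}$, $M_0:=S$. We have cofiber sequences
\begin{equation}\label{tower}
M_k\stackrel{h}{\to}M_k\wedge MU\stackrel{j}{\to}M_{k+1}\stackrel{\partial}{\to}\Sigma M_k\ .
\end{equation}
The spectrum $M_k$ is of finite type, with cells in even dimensions $\ge2k$. So $M_k\wedge MU$ is a wedge of even suspensions of $MU$, and $\pi_nM_k$ is finite for odd $n$. The map $h$ is rationally injective on homotopy groups and has a torsion-free target. Hence
\begin{equation}\label{tors}
\im(\partial:\pi_{n+1}M_{k+1}\to\pi_nM_k)=(\pi_nM_k)_{tors}\ .
\end{equation}
By definition $F^s\pi^S_m$ is the image of $\partial^s:\pi_{m+s}M_s\to\pi^S_m$. It vanishes for $s>m$. By (\ref{tors}) we have $F^0=F^1$ if $m>0$, and $F^k=F^{k+1}$ if $m+k$ is odd. For $m>0$ the quotient $F^s/F^{s+1}$ can therefore be non-zero only if $1\le s\le m$ and $m+s$ is even.

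\begin{ddd}
A $(U,fr)^k$-manifold is a compact manifold with faces $N$, with an ordered list of faces $\partial_1N,\dots,\partial_kN$ such that a point in a corner of codimension $r$ lies in exactly $r$ of them. It comes with hermitean bundles $T_1,\dots,T_k$, a stable isomorphism $TN\cong T_1\oplus\dots\oplus T_k$, and unitary trivializations of $T_i$ near $\partial_iN$. Its corner is the closed framed manifold $\partial_1N\cap\dots\cap\partial_kN$.
\end{ddd}

For $k=0$ this is a closed framed manifold, which is its own corner. The last face of a $(U,fr)^{k+1}$-manifold $X$ is a $(U,fr)^k$-manifold. If $T_{k+1}=0$, then $X$ is called a zero bordism of this face.

\begin{theorem}[Laures \cite{La00}]
The bordism group of $n$-dimensional $(U,fr)^k$-manifolds is $\pi_nM_k$. The map $\partial$ corresponds to taking the last face.
\end{theorem}

We use tangential instead of normal structures, and we fix the signs of connecting maps so that they correspond to oriented boundaries. By (\ref{tors}) every odd-dimensional $(U,fr)^k$-manifold is bordant to a last face. After attaching the bordism we see that it is itself a last face.

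A hermitean connection $\nabla_i$ on $T_i$ is called \emph{adapted} if it is the trivial connection near $\partial_iN$. The Thom isomorphism identifies $H^*(M_k;\Q)$ with the span of those monomials in the Chern classes $c_j(T_i)$ which involve every index $i$. The value of such a class on $[N]$ is the integral of its Chern--Weil form with respect to adapted connections.

For a bundle $T$ of rank $r$ define virtual bundles $\gamma^j(T)$ by
$$\sum_j\gamma^j(T)z^j=\sum_i\Lambda^iT\,z^i(1-z)^{r-i}\ .$$
They come from virtual representations of $U(r)$ and do not change if we add a trivial bundle to $T$. For $j\ge1$ they have dimension zero, and $\ch\,\gamma^j(T)$ starts with $c_j(T)$. We give $\gamma^j$ the weight $j$. By a \emph{monomial} we mean an expression $\rho=\rho_1\otimes\dots\otimes\rho_k$, where each $\rho_i$ is a non-empty product of classes $\gamma^j$, $j\ge1$. For $k=0$ the only monomial is $1$. We set
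$$\Phi(\rho):=\prod_{i=1}^k\Td(T_i)\,\ch\,\rho_i(T_i)\in\prod_nH^{2n}(M_k;\Q)$$
and extend $\Phi$ linearly.

We have $K^0(BU)=\Z[[\gamma^1,\gamma^2,\dots]]$. Using the Thom class which induces the Todd genus we identify $K^0(M_k)$ with the group of all formal integral sums of monomials. The group $K_{2t}(M_k)$ is free on the dual basis, $K_{odd}(M_k)=0$, and
\begin{equation}\label{rr}
\langle\rho,w\rangle=\langle\Phi(\rho),\ch(w)\rangle\ ,\qquad w\in K_{2t}(M_k)\otimes\Q\ .
\end{equation}

\begin{ddd}
Let $R_{k,t}$ be the free abelian group on the monomials of weight at most $t$. We call $\rho\in R_{k,t}$ balanced if the component $\Phi(\rho)_{2t}$ of degree $2t$ vanishes. The balanced elements form a lattice $R^0_{k,t}$, and we define the torus
$$U_{k,t}:=\Hom(R^0_{k,t},\R/\Z)\ .$$
\end{ddd}

\begin{lem}\label{lin}
Let $L$ be $\Q$ or $\R$. A homomorphism $R_{k,t}\to L/\Z$ vanishes on $R^0_{k,t}$ if and only if it has the form $\rho\mapsto\langle\Phi(\rho),z\rangle$ with $z\in H_{2t}(M_k;L)$.
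\end{lem}
\begin{proof}
The map $\Phi(\cdot)_{2t}$ embeds $R_{k,t}/R^0_{k,t}$ as a finitely generated subgroup of $H^{2t}(M_k;\Q)$. This subgroup is free. So a homomorphism from it to $L/\Z$ lifts to $L$, and the lift extends linearly. The converse is clear.
\end{proof}

\section{Dirac operators on doubles and $\eta^{an}$}

In this Section we construct the analytic invariant. The only analytic input is the index theorem for manifolds with boundary.

Let $P$ be a closed stably complex manifold of odd dimension, with a hermitean connection $\nabla$ on its stable tangent bundle. Let $E$ be a virtual hermitean bundle with connection on $P$. Choose a Riemannian metric and a $Spin^c$-connection $\nabla^{LC,L}$ which extends the Levi-Civita connection, and let $D_P$ be the Dirac operator. We put
$$e(P,\nabla,E):=\Big[\int_P\widetilde\Td(\nabla,\nabla^{LC,L})\wedge\ch(\nabla^E)-\xi(D_P\otimes E)\Big]\in\R/\Z\ .$$
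Here $\xi=\frac12(\eta+\dim\ker)$ is the reduced $\eta$-invariant, and $\widetilde\Td$ is the transgression form from the $Spin^c$ index form of $\nabla^{LC,L}$ to $\Td(\nabla)$. We use the sign conventions of \cite[Sections 2 and 3]{BN}. If $P$ is the boundary of a stably complex manifold $W$ over which $\nabla$ and $(E,\nabla^E)$ extend, then the index theorem of \cite{APS} and Stokes' theorem give
\begin{equation}\label{aps}
e(P,\nabla,E)=\Big[\int_W\Td(\nabla)\wedge\ch(\nabla^E)\Big]\in\R/\Z\ .
\end{equation}

Now let $N$ be a $(U,fr)^k$-manifold with adapted connections, and put $\nabla:=\bigoplus_i\nabla_i$. Choose boundary defining functions $r_i:N\to[0,\infty)$ for the faces $\partial_iN$. The iterated double of $N$ is
$$\hat N:=\{(x,v)\in N\times\R^k\:|\:v_i^2=r_i(x)\mbox{ for }i=1,\dots,k\}\ .$$
At a point of $N$, the functions $r_i$ which vanish there are part of a coordinate system. Replacing them by the corresponding $v_i$ gives coordinates on $\hat N$. So $\hat N$ is a closed manifold, and the projection $\pi:\hat N\to N$ is smooth. The differentials of the $k$ defining equations are linearly independent. They give an isomorphism $T\hat N\oplus\R^k\cong\pi^*TN\oplus\R^k$, and hence a stably complex structure on $\hat N$ with connection $\pi^*\nabla$. The sheet on which all $v_i$ are positive is mapped by $\pi$ diffeomorphically onto the interior of $N$, preserving orientations.

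Let $T_i^+\to\hat N$ be the bundle with connection which equals $\pi^*T_i$ on $\{v_i\ge0\}$ and is trivial on $\{v_i\le0\}$. The two pieces are glued by the given trivialization near $\partial_iN$. For a monomial we put $\rho(T^+):=\bigotimes_i\rho_i(T_i^+)$, and we extend this linearly.

\begin{ddd}
If $\dim N=2t-1$, then we define
$$\eta(N,\rho):=e(\hat N,\pi^*\nabla,\rho(T^+))\in\R/\Z\ .$$
We let $\eta^{an}(N)\in U_{k,t}$ be the restriction of $\eta(N,\cdot)$ to $R^0_{k,t}$.
\end{ddd}

The definition of $\eta(N,\rho)$ and the next lemma apply equally to arbitrary virtual representations $\rho_i$ of dimension zero.

\begin{lem}\label{face}
Let $N$ be the last face of a $(U,fr)^{k+1}$-manifold $X$ with adapted connections which extend those of $N$. Then
$$\eta(N,\rho)=\Big[\int_X\Phi(\rho)(\nabla_1,\dots,\nabla_k)\wedge\Td(\nabla_{k+1})\Big]\in\R/\Z\ .$$
\end{lem}
\begin{proof}
We extend $r_1,\dots,r_k$ to defining functions on $X$ which are constant in the direction of a collar of $N$. We then double $X$ along the first $k$ faces only. The result $\hat X$ is a stably complex manifold with boundary $\hat N$, and the bundles $T_i^+$ extend to it. Since $\nabla_{k+1}$ is trivial near $N$, formula (\ref{aps}) gives
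$$\eta(N,\rho)=\Big[\int_{\hat X}\prod_{i=1}^{k+1}\pi^*\Td(\nabla_i)\wedge\prod_{i=1}^k\ch(\nabla^{\rho_i(T_i^+)})\Big]\ .$$
The form $\ch(\nabla^{\rho_i(T_i^+)})$ vanishes near $\{v_i\le0\}$, because there the connection is flat and $\rho_i$ has dimension zero. So only the positive sheet contributes.
\end{proof}

\begin{prop}
The element $\eta^{an}(N)$ is independent of all geometric choices and defines a homomorphism $\eta^{an}:\pi_{2t-1}M_k\to U_{k,t}$.
\end{prop}
\begin{proof}
It is additive under disjoint unions. If $X$ is a zero bordism of $N$ and $\rho$ is balanced, then the integrand in Lemma \ref{face} vanishes identically in degree $2t$. Thus $\eta^{an}(N)=0$ for all choices. If $N$ and $N'$ are bordant, then we apply this to $N\sqcup-N$ and $N'\sqcup-N$, with the same choices on $-N$.
\end{proof}

\section{The invariant $\eta^{top}$ and the index theorem}

In this Section we define the topological invariant and state the main results. Up to sign, $\eta^{top}$ is the universal $\eta$-invariant \cite{Bu1} of the spectrum $M_k$.

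We write $M_k\Q$ and $M_k\Q/\Z$ for the smash products with Moore spectra, $\delta:M_k\Q/\Z\to\Sigma M_k$ for the Bockstein map, and $h_K$ for the Hurewicz map of $K$-homology. Since $x\in\pi_{2t-1}M_k$ has finite order, we have $x=\delta\hat x$ for some $\hat x\in\pi_{2t}(M_k\Q/\Z)$. This lift is unique up to the image of an element $z\in\pi_{2t}(M_k\Q)=H_{2t}(M_k;\Q)$. By (\ref{rr}) such an element changes $\langle\rho,h_K\hat x\rangle\in\Q/\Z$ by $\langle\Phi(\rho),z\rangle$, which is zero for balanced $\rho$.

\begin{ddd}
We define $\eta^{top}:\pi_{2t-1}M_k\to U_{k,t}$ by $\eta^{top}(x)(\rho):=-\langle\rho,h_K\hat x\rangle$. We further put
$$I_{k,t}:=\eta^{an}\big(\ker(\partial^k:\pi_{2t-1}M_k\to\pi^S_{2t-1-k})\big)\subseteq U_{k,t}\ .$$
\end{ddd}

\begin{theorem}\label{main}
Let $m,s\ge1$ be such that $m+s=2t$ is even, and put $k:=s-1$.
\begin{enumerate}
\item We have $\eta^{an}=\eta^{top}:\pi_{2t-1}M_k\to U_{k,t}$.
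\item The kernel of this map is the image of $\partial^2:\pi_{2t+1}M_{k+2}\to\pi_{2t-1}M_k$.
\item Sending the corner of $N$ to the class of $\eta^{an}(N)$ defines a homomorphism
$$F^s\pi^S_m\to U_{k,t}/I_{k,t}$$
whose kernel is exactly $F^{s+1}\pi^S_m$.
\item For every homomorphism $\chi:F^s\pi^S_m/F^{s+1}\pi^S_m\to\R/\Z$ there exists $\rho\in R^0_{k,t}$ such that
$$\chi([Z])=\eta(N,\rho)$$
for every $(U,fr)^k$-manifold $N$ of dimension $2t-1$, where $Z$ is its corner.
\end{enumerate}
\end{theorem}

By Section \ref{seccorn}, every non-zero element of $\pi^S_m$ is detected in this way for exactly one $s\le m$. For $s=1$ we have $U_{0,t}=\R/\Z$, and the first assertion is the secondary index theorem.

Let $w_j$ be the largest integer $w$ such that $a^j\equiv1$ modulo $w$ for all $a$ prime to $w$. Thus $w_1=2$, $w_2=24$, and $p$ divides $w_j$ if and only if $p-1$ divides $j$.

\begin{prop}\label{indet}
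In the situation of Theorem \ref{main}, the group $I_{k,t}$ is isomorphic to the subgroup of classes in the Adams--Novikov term $E_2^{s,2t}$ which are hit by differentials. It is annihilated by $\prod_{1\le j\le s/2-1}w_j$. It vanishes for $s\le3$, and for an odd prime $p$ it has no $p$-torsion if $s\le2p$. For suitable $m$ it has $2$-torsion if $s=4$, and $p$-torsion if $s=2p+1$.
\end{prop}

The first assertion of the theorem is proved in Section \ref{secf}. The rest of the theorem and the proposition are proved in Section \ref{secker}.

\section{The relation of $\eta^{an}$ and $\eta^{top}$ with Chern numbers}\label{secf}

As in \cite{BN}, we compare both invariants with characteristic numbers of a manifold which has one more face. For $y\in\pi_{2t}M_{k+1}$ and $\rho\in R_{k,t}$ we put
$$f(y,\rho):=\big\langle\Phi(\rho)\,(\Td(T_{k+1})-1),y\big\rangle\in\Q\ .$$
This makes sense since every term of this class involves all of $T_1,\dots,T_{k+1}$.

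\begin{prop}\label{compare}
For balanced $\rho$ we have
$$\eta^{an}(\partial y)(\rho)=[f(y,\rho)]=\eta^{top}(\partial y)(\rho)\in\R/\Z\ .$$
\end{prop}
\begin{proof}
Represent $y$ by a manifold $X$. Since $\int_X\Phi(\rho)(\nabla_1,\dots,\nabla_k)=0$, the first equality is Lemma \ref{face}.

For the second, let $\sigma:MU\to H\Q=S\Q$ be the rational Thom class. It preserves the unit and so extends to a map of cofiber sequences
\begin{equation}\label{ladder}
\begin{array}{ccccccc}
S&\to&MU&\to&\overline{MU}&\stackrel{\partial}{\to}&\Sigma S\\
\|&&\downarrow{\scriptstyle\sigma}&&\downarrow{\scriptstyle\bar\sigma}&&\|\\
S&\to&S\Q&\to&S\Q/\Z&\stackrel{\delta}{\to}&\Sigma S\ .
\end{array}
\end{equation}
We smash it with $M_k$. Then $\hat x:=(1\wedge\bar\sigma)y$ is a lift of $\partial y$. Since $K_{odd}(M_k)=0$, there is a class $w\in K_{2t}(M_k\wedge MU)$ with $j_*w=h_Ky$. By the middle square, $h_K\hat x$ is the reduction of $(1\wedge\sigma)_*w\in K_{2t}(M_k)\otimes\Q$. From (\ref{rr}) we get
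$$\langle\rho,h_K\hat x\rangle=\big[\langle\Phi(\rho)\times1,\ch(w)\rangle\big]\in\Q/\Z\ .$$
On the other hand, the pairing of $w$ with the product of $\rho$ and the $K$-theory Thom class of $MU$ is an integer, and it equals $\langle\Phi(\rho)\times\Td,\ch(w)\rangle$. Subtracting gives
$$-\langle\rho,h_K\hat x\rangle=\big[\langle\Phi(\rho)\times(\Td-1),\ch(w)\rangle\big]\ .$$
The cohomology class on the right is pulled back along $j$, and $j_*\ch(w)$ is the rational Hurewicz image of $y$. So the right-hand side is $[f(y,\rho)]$.
\end{proof}

By (\ref{tors}) every element of $\pi_{2t-1}M_k$ has the form $\partial y$. This proves the first assertion of Theorem \ref{main}.

Here is an example. For $\kappa:=\gamma^1-(\gamma^1)^2+\gamma^2$ we have $\Phi(\kappa)_2=c_1$ and $\Phi(\kappa)_4=(c_1^2-c_2)-c_1^2+c_2=0$. Hence the part $\rho$ of $\kappa^{\otimes k}$ of weight at most $t=k+1$ is balanced. The disc $D^2$ with the Lie framing on its boundary has relative Chern number $1$. Taking $X=(D^2)^{k+1}$ we find
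\begin{equation}\label{example}
\eta((D^2)^k\times S^1,\rho)=\Big[\int_Xc_1(T_1)\cdots c_1(T_k)\frac{c_1(T_{k+1})}{2}\Big]=\Big[\frac12\Big]\ .
\end{equation}
The corner represents the $(k+1)$-st power of the Hopf map. For $k=2$, where $I_{k,t}=0$, this detects the element of order two in $\pi^S_3$, which the complex $e$-invariant misses. For $k=3$ the corner bounds, so that $I_{3,4}$ has even order.

\section{The kernel and the indeterminacy}\label{secker}

In this Section we pass from $K$-theory back to complex bordism. The tool is the theorem of Hattori \cite{Ha} and Stong \cite{St} that $h_K:\pi_*MU\to K_*(MU)$ is a split injection of abelian groups.

\begin{proof}[End of the proof of Theorem \ref{main}]
If $x\in\im(\partial^2)$, then $x=\partial y$ with $y$ of finite order by (\ref{tors}). So $f(y,\rho)=0$ for all $\rho$, and $\eta^{top}(x)=0$.

Conversely, let $\eta^{top}(x)=0$. By Lemma \ref{lin} we can change the lift $\hat x$ by a rational class so that $\langle\rho,h_K\hat x\rangle=0$ for all $\rho\in R_{k,t}$. The same holds for monomials of weight greater than $t$. Indeed, $\hat x$ comes from the $2t$-skeleton of $M_k$, and on this skeleton such a monomial vanishes because its Chern character does. Hence $h_K\hat x=0$ in $K_{2t}(M_k)\otimes\Q/\Z$.

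Since $M_k\wedge MU$ is a wedge of even suspensions of $MU$, the Hattori--Stong theorem shows that
$$h_K:\pi_{2t}(M_k\wedge MU\Q/\Z)\to K_{2t}(M_k\wedge MU\Q/\Z)$$
is injective. By naturality it annihilates $h(\hat x)$. So $h(\hat x)=0$, and by (\ref{tower}) we have $\hat x=\partial\hat y$ for some $\hat y\in\pi_{2t+1}(M_{k+1}\Q/\Z)$. Then $x=\pm\partial(\delta\hat y)$. The class $\delta\hat y$ has finite order and therefore lies in the image of $\partial$. This proves the second assertion.

The map $\partial^k$ sends $\pi_{2t-1}M_k$ onto $F^k\pi^S_m=F^s\pi^S_m$. So the homomorphism in the third assertion is well defined. We have $\eta^{an}(x)\in I_{k,t}$ if and only if $x\in\ker(\partial^k)+\im(\partial^2)$. This is equivalent to $\partial^kx\in F^{k+2}\pi^S_m=F^{s+1}\pi^S_m$.

Finally, consider the finite group $G:=\pi_{2t-1}M_k/\im(\partial^2)$. The functions $\eta(\cdot,\rho)$ with $\rho\in R^0_{k,t}$ form a group of characters of $G$. By the second assertion they separate points, so they are all characters of $G$. One of these is $\chi\circ\partial^k$. This proves the fourth assertion.
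\end{proof}

\begin{proof}[Proof of Proposition \ref{indet}]
The Adams--Novikov spectral sequence is the one of the exact couple (\ref{tower}). Thus $E_1^{s,2t}=\pi_{2t}(M_s\wedge MU)$ and $d_1=h\circ j$. By exactness,
\begin{equation}\label{cmap}
c:\pi_{2t-1}M_k\to E_2^{s,2t}\ ,\qquad c(\partial y):=[h(y)]
\end{equation}
is well defined and has kernel $\im(\partial^2)$. This is also the kernel of $\eta^{an}$. Hence $I_{k,t}\cong c(\ker\partial^k)$. The latter group consists of the classes $[h(y)]$ with $\partial^sy=0$, and these are the classes hit by differentials.

It follows that $I_{k,t}$ has a filtration whose quotients are the images of
$$d_{2j+1}:E_{2j+1}^{s-2j-1,2t-2j}\to E_{2j+1}^{s,2t}\ ,\qquad j\ge1\ .$$
Since $E_2^{0,*}$ vanishes in positive degrees, only $j\le s/2-1$ contributes.

We now use the usual weight argument. Localize at $p$, and let $a$ be prime to $p$. The group $E_2^{*,2n}$ is $\Ext^*(\mathcal O,\omega^n)$ on the moduli stack of formal groups. Multiplication by $a$ is a natural automorphism of formal groups, and so it acts naturally on all quasi-coherent sheaves. It acts on $\mathcal O$ by $1$ and on $\omega^n$ by $a^n$. The two induced actions on $\Ext$ agree, so $a^n-1$ annihilates $E_2^{*,2n}$. The image of $d_{2j+1}$ is therefore annihilated by $a^t-1$ and by $a^{t-j}-1$, hence by $a^j-1$. As $a$ and $p$ are arbitrary, it is annihilated by $w_j$. This gives the bound on the exponent, and the vanishing for $s\le3$.

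If $p$ is odd and $s\le2p$, then $p$-torsion could only arise for $j=p-1$ and $s=2p$. The differential then starts on the $1$-line, which at odd primes consists of permanent cycles \cite[Section 5.3]{Ra}. Sharpness follows from (\ref{example}) with $k=3$, and from the Toda differential, by which $d_{2p-1}(\beta_{p/p})$ is a non-zero element of filtration $2p+1$ \cite[Section 4.4]{Ra}.
\end{proof}

\section{Modular Dirac operators}\label{secmod}

In this Section we specialize $\eta^{an}$ to the elliptic genus and compare the result with \cite{BN}. We keep the notation of Theorem \ref{main} and assume that $k\ge1$.

Fix a level $\ell\ge4$ and a primitive $\ell$-th root of unity $\zeta$, and put $A:=\Z[\frac1\ell,\zeta]$. The elliptic genus is given by the series
$$C(T)(q)=a(q)^{\mathrm{rk}\,T}\Lambda_{-\zeta}T^*\otimes\bigotimes_{n\ge1}\Lambda_{-\zeta q^n}T^*\otimes\Lambda_{-\zeta^{-1}q^n}T\otimes S_{q^n}(T\oplus T^*)\ ,$$
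where $a(q)\in A[[q]]$ is such that $C=1$ on trivial bundles. The coefficients of $\Td(T)\ch\,C(T)(q)$ in degree $2j$ are modular forms of weight $j$ for $\Gamma=\Gamma_1(\ell)$, see \cite[Section 3]{BN}.

Let $MF_t\subset\C[[q_1,\dots,q_k]]$ be spanned by the products $g_1(q_1)\cdots g_k(q_k)$ of modular forms of total weight $t$. Let $\Delta$ be spanned by the series which are independent of at least one variable. Extending $\eta(N,\cdot)$ linearly over $A$ we define
$$\eta^\Gamma(N):=\Big[\eta\Big(N,\bigotimes_{i=1}^k(C(T_i)(q_i)-1)\Big)\Big]\in U^\Gamma_{k,t}:=\frac{\C[[q_1,\dots,q_k]]}{A[[q_1,\dots,q_k]]+MF_t+\Delta}\ .$$
Let $\cM$ be the stack of formal groups of height at most two over $A$-algebras. The groups $H^s(\cM,\omega^t)$ form the elliptic Adams--Novikov $E_2$-term with coefficients in $A$.

\begin{prop}
\begin{enumerate}
\item The map $\eta^\Gamma$ is the composition of $\eta^{an}=\eta^{top}$ with a homomorphism $U_{k,t}\to U^\Gamma_{k,t}$. It only depends on the framed bordism class of the corner if $s\le3$, or if $\ell$ is divisible by $2$ and by all primes less than $s/2$.
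\item For $k=1$ it is the tertiary invariant of \cite{BN}.
\item If $\eta^\Gamma(N)=0$, then the class $c([N])$ of (\ref{cmap}) maps to zero in $H^s(\cM,\omega^t)$.
\end{enumerate}
\end{prop}
\begin{proof}
Expand $\bigotimes_i(C(T_i)(q_i)-1)$ in monomials, and let $\rho(q)$ be the part of weight at most $t$. Since $N$ is a last face, Lemma \ref{face} shows that $\eta^\Gamma(N)=[\eta(N,\rho(q))]$. Multiplying out the product shows that $\langle\Phi(\rho(q)),z\rangle\in MF_t+\Delta$ for all $z\in H_{2t}(M_k;\R)$. By Lemma \ref{lin}, extending a character from $R^0_{k,t}$ to $R_{k,t}$ and evaluating it on $\rho(q)$ gives a well defined homomorphism $U_{k,t}\to U^\Gamma_{k,t}$. Its target is a $\Z[\frac1\ell]$-module. Under the stated conditions it therefore annihilates $I_{k,t}$, by Proposition \ref{indet}.

Let $k=1$, and let $N$ be the last face of $X$. Put $C_1:=C(T_1)(q)$ and $C_2:=C(T_2)(0)$. By \cite[Section 6]{BN} the tertiary invariant is represented by $\int_X\Td(TX)\ch(C_1C_2)$. By Lemma \ref{face} ours is represented by $\int_X\Td(TX)\ch(C_1-1)$. We have
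$$C_1C_2-(C_1-1)=(C_1-1)(C_2-1)+C_2\ .$$
The first summand contributes a series of indices on the closed iterated double of $X$, which lies in $A[[q]]$. The second contributes a constant. This proves the second assertion.

For the third, let $E$ be the elliptic spectrum whose coefficients are the modular forms for $\Gamma$ over $A$, with poles allowed at the cusps. We use two known facts. First, $E_*$ is Landweber exact of height two \cite{Fr}, so that $\mathrm{Spec}(E_*)/\mathbb G_m\to\cM$ is affine and faithfully flat \cite{Na}. Second, the $q$-expansion $K_0E\to A((q))$ is injective with torsion-free cokernel, since $K_0E$ is the ring of divided congruences \cite{La99,La00}.

Let $\cE$ be the direct image on $\cM$ of the structure sheaf. Then $\cE/\mathcal O$ is flat, and tensor products with $\cE$ have no higher cohomology. For the flat sheaf $\cF:=(\cE/\mathcal O)^{\otimes k}\otimes\omega^t$ we get $H^1(\cM,\cF)\cong H^s(\cM,\omega^t)$. Write $[N]=\partial y$ and $\hat x=(1\wedge\bar\sigma)y$. The elliptic genus sends the primitive class $h(\hat x)$ to a section $u$ of $\cF\otimes\Q/\Z$. The rows of (\ref{ladder}), smashed with $M_k$, are short exact in $MU$-homology. By naturality of connecting maps, the Bockstein of $u$ in $H^1(\cM,\cF)$ corresponds up to sign to the image of $c([N])$. So it suffices to lift $u$ to a section of $\cF\otimes\Q$.

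We claim that a section of $\cF\otimes\Q/\Z$ is determined by its $q$-expansion modulo $\Delta$. Since $\cF$ is flat, $\cF/p$ has no $v_1$-torsion. So the section is determined by its restriction to the locus of height at most one, and hence by its value on the multiplicative group, which is a faithfully flat cover of this locus. This value lies in $(K_0E/A)^{\otimes_Ak}\otimes\Q/\Z$. As $A$ is a Dedekind ring, the second fact says that $K_0E/A$ is a pure submodule of $A((q))/A$. Furthermore $P\otimes_AA((q))\to P((q))$ is injective for every $A$-module $P$. Applying this to one factor at a time proves the claim.

The $q$-expansion of $u$ is $\langle\rho(q),h_K\hat x\rangle$, which represents $-\eta^\Gamma(N)$ by the first assertion. If this class vanishes, then the $q$-expansion of $u$ agrees modulo $\Delta$ with the reduction of an element $g\in MF_t$. Applying a $\Q(\zeta)$-linear projection $\C\to\Q(\zeta)$ to all coefficients we can assume that $g$ is defined over $\Q(\zeta)$. Then $g$ gives a section of $\cF\otimes\Q$, which lifts $u$ by the claim.
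\end{proof}

For $s=2$ the map $E_2^{2,2t}[\frac1\ell]\to H^2(\cM,\omega^t)$ is injective, see \cite{La99} and \cite[Section 5]{BN}. The proposition then gives (\ref{old}).

\section{Optimality of the codimension}\label{secopt}

In this Section we allow other tangential structures and show that the corners in Theorem \ref{main} cannot be avoided.

Let $\cB=(B_1,\dots,B_k)$ be a list of connected pointed spaces over $BSO$. The base points give units $S\to MB_i$ with cofibers $\overline{MB_i}$. We put $M\cB:=\bigwedge_i\overline{MB_i}$ and let $\partial_\cB:M\cB\to\Sigma^kS$ be the product of the connecting maps. Geometrically, the summand $T_i$ now carries a $B_i$-structure, and $\partial_\cB$ takes the corner \cite{La00}. We call $\cB$ \emph{multiplicative} if every $MB_i$ has a product with this unit. The unitary, special unitary, symplectic, spin and string structures and their higher connected covers are examples.

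\begin{ddd}
The list $\cB$ detects $\alpha\in\pi^S_m$ if $\alpha=\partial_\cB x$ for some $x\in\pi_{m+k}M\cB$, and every such $x$ has non-zero image in the Bousfield localization of $M\cB$ at $K$.
\end{ddd}

Indices, rational characteristic numbers and the universal $\eta$-invariant \cite[Section 2.4]{Bu1} all factor over the $K$-localization. So if $\cB$ does not detect $\alpha$, then no invariant of this kind on $\cB$-manifolds distinguishes $\alpha$ from zero. By Theorem \ref{main}, the list of $s-1$ copies of $BU$ detects every element of filtration exactly $s$.

Let $p$ be an odd prime, and from now on put $q:=2p-2$. We consider the usual elements $\alpha_1\in\pi^S_{q-1}$ and $\beta_1\in\pi^S_{pq-2}$ of order $p$, and define
$$\theta_{2n}:=\beta_1^n\ ,\qquad\theta_{2n+1}:=\alpha_1\beta_1^n\ .$$

\begin{theorem}\label{optimal}
Let $s\ge3$ and $p>s^2$. Then $\theta_s$ has Adams--Novikov filtration exactly $s$, and no multiplicative list of length $k\le s-2$ detects it. If $s$ is odd, then no list of length $k\le1$ detects it, whether multiplicative or not.
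\end{theorem}

For $s=2$ the corresponding statement is the familiar fact that $\beta_1$ is $K$-locally trivial. In the proof we distinguish two cases according to the first Wu class, in the spirit of Browder's Wu orientations \cite{Br}. We write $u\in H^0(MB;\F_p)$ for the Thom class.

\begin{lem}\label{survive}
Let $s\ge3$ and $p>s^2$. If $P^1u=0$, then $\theta_s$ has non-zero image in $\pi_*MB$. Moreover, the mod $p$ Adams filtration of $\theta_s$ is exactly $s$.
\end{lem}
\begin{proof}
We localize at $p$. There is a splitting of $H$-spaces $BSO\simeq W\times W^\perp$, where $W$ has homotopy groups $\Z_{(p)}$ in degrees $q,2q,\dots$ and no others. By the Adams conjecture, the map from $BSO$ to the classifying space of $p$-local spherical fibrations factors over $W$ \cite[Chapter V]{Ma}. The Wu class in $H^q(W;\F_p)=\F_p$ is non-zero, since $P^1u\ne0$ on $MSO$. Let $W_0$ be its homotopy fiber. Then $W_0$ again has homotopy groups $\Z_{(p)}$ in degrees $q,2q,\dots$ and no others. By assumption there is a map $MB\to MW_0$ which preserves the unit. So it suffices to treat $MW_0$.

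Let $m$ be the degree of $\theta_s$. We have $m\equiv-s$ modulo $q$ and $m+1\le spq/2$. We first show:
\begin{equation}\label{sparse}
\begin{array}{c}
\mbox{if $H^n(W_0;\F_p)\ne0$ and $n\le m+1$,}\\
\mbox{then $n\equiv r$ modulo $q$ for some $0\le r<p$.}
\end{array}
\end{equation}
By the Postnikov tower it suffices to check this for $\prod_{j\ge1}K(\Z,jq)$. By \cite{Ca} the cohomology of this product is free graded commutative on certain admissible classes
$$\beta^{\epsilon_1}P^{i_1}\cdots\beta^{\epsilon_l}P^{i_l}\iota_{jq}\ ,\qquad i_\nu\ge p\,i_{\nu+1}\ ,\quad i_l\ge1\ ,\quad l\ge0\ .$$
Such a generator has degree $aq+b$, where $a=j+\sum i_\nu$ and $b=\sum\epsilon_\nu\le l$. In a product of generators of degree at most $m+1$, the sum of the numbers $a$ is at most $sp/2<p^2$. Hence $l\le2$ for every factor. If $l=2$, then $a>p\ge2s$. So every factor satisfies $b\le a/s$, except for the generators $\beta P^i\iota_{jq}$ with $i+j<s$. There are fewer than $s^2/2$ of these, and each occurs at most once since its degree is odd. The sum of the numbers $b$ is therefore less than $p/2+s^2/2<p$. This proves (\ref{sparse}).

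In the mod $p$ Adams spectral sequence, $\theta_{2n+\epsilon}$ is represented by $h_0^\epsilon b_0^n$, of filtration $2n+\epsilon=s$. Consider the subalgebra $\F_p[P^1]/(P^1)^p$ of the Steenrod algebra. Its cohomology is the tensor product of an exterior algebra on $h_0$ and a polynomial algebra on $b_0$. Since $P^1u=0$, the bottom class splits off from $H^*(MW_0;\F_p)$ as a module over this subalgebra. So $h_0^\epsilon b_0^n$ has non-zero image in the $E_2$-term for $MW_0$.

A differential hitting this image would start in stem $m+1$ and in a filtration $s'\le s-2$. For the sphere, the $E_2$-term in filtration $s'$ is concentrated in non-negative stems congruent to $-e$ modulo $q$ with $0\le e\le s'$. This is seen from the generators of the May spectral sequence \cite[Section 3.2]{Ra}. Filtering $H^*(MW_0;\F_p)$ by degree and using (\ref{sparse}) we would get
$$1-s\equiv m+1\equiv r-e\pmod q\ ,\qquad0\le r<p\ ,\quad0\le e\le s-2\ .$$
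This is impossible since $1\le r-e+s-1\le p+s-2<q$. So the image of $\theta_s$ in $\pi_mMW_0$ is non-zero and of filtration exactly $s$. Both assertions follow.
\end{proof}

Let $S/p$ be the Moore spectrum and $\iota:S\to S/p$ its unit.

\begin{lem}\label{lift}
Let $p\ge5$, and assume that $P^1u\ne0$ on every $MB_i$. Let $n\ge k\ge1$. Assume either that $\cB$ is multiplicative, or that $k=1$ and $n$ is odd. Then $\iota\theta_n$ lies in the image of $\partial_\cB\wedge1:\pi_{*+k}(M\cB\wedge S/p)\to\pi_*(S/p)$.
\end{lem}
\begin{proof}
We again localize at $p$. The first $k$-invariant of $S/p$ is $P^1$. Hence the Atiyah--Hirzebruch differential
$$H_q(MB_i;\F_p)\to H_0(MB_i;\pi_{q-1}(S/p))$$
is dual to $P^1$ and is surjective. Thus $\alpha_1$ maps to zero in $MB_i\wedge S/p$, and the unit extends to a map $C\alpha_1\to MB_i\wedge S/p$ from the cone of $\alpha_1$. If $k=1$ and $n$ is odd, then $\theta_n$ is a multiple of $\alpha_1$, and we are done by exactness.

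In the multiplicative case let $Y$ be the summand of $(C\alpha_1)^{\wedge(p-1)}$ obtained by averaging over the symmetric group, whose order is prime to $p$. It contains the bottom cell, and we put $\bar Y:=Y/S$. The unit of $BP$ also extends over $C\alpha_1$, and we multiply to get a map $Y\to BP$. The top cell of $C\alpha_1$ maps to a generator $t_1$ of $H_q(BP;\F_p)$. So the symmetric tensors which form a basis of $H_*(Y;\F_p)$ map to the non-zero classes $\binom{p-1}{j}t_1^j$, $0\le j<p$. Hence the cofiber of $Y\to BP$ has its first cell in dimension $pq$. It follows that
$$\pi_q\bar Y\to\pi_q\overline{BP}\qquad\mbox{and}\qquad\pi_{pq}(\bar Y\wedge\bar Y)\to\pi_{pq}(\overline{BP}\wedge\overline{BP})$$
are surjective. Since $\alpha_1\in F^1$ and $\beta_1\in F^2$, the element $\alpha_1$ lifts to $\bar Y$ and $\beta_1$ lifts to $\bar Y\wedge\bar Y$. Taking products, $\theta_n$ lifts to $\bar Y^{\wedge n}$, and hence to $\bar Y^{\wedge k}$.

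The products on $MB_i$ and $S/p$ give maps $Y\to MB_i\wedge S/p$ which extend the units. They induce maps $\bar Y\to\overline{MB_i}\wedge S/p$ which cover $\Sigma\iota$. Smashing these together and multiplying in $S/p$ we get a map $\bar Y^{\wedge k}\to M\cB\wedge S/p$ which covers $\Sigma^k\iota$. It sends the lift of $\theta_n$ to a lift of $\iota\theta_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
As a product, $\theta_s$ has Adams--Novikov filtration at least $s$. This filtration is at most the Adams filtration, which is $s$ by Lemma \ref{survive}.

Every element in the image of $\partial_\cB$ maps to zero in every $\pi_*MB_i$. So if $P^1u=0$ for some $i$, then $\theta_s$ is not in this image by Lemma \ref{survive}, and it is not detected.

Otherwise Lemma \ref{lift} gives a lift $x'\in\pi_*(M\cB\wedge S/p)$ of $\iota\theta_{s-2}$. For $k=0$ we take $x'=\iota\theta_{s-2}$. Let $V(1)$ be the cofiber of the Adams self map of $S/p$. It is $K$-acyclic \cite{Ad}. By \cite{Sm}, for $p\ge5$ the element $\beta_1$ is the composition of the inclusion of the bottom cell of $V(1)$, the self map $v_2$, and the projection to the top cell. In particular $\beta_1=g\circ\iota$ for a map $g:\Sigma^{pq-2}S/p\to S$ which factors over a suspension of $V(1)$. Put $x:=(1\wedge g)x'\in\pi_*M\cB$. Then
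$$\partial_\cB x=\pm g\iota\theta_{s-2}=\pm\theta_s\ .$$
But $x$ factors over a suspension of the $K$-acyclic spectrum $M\cB\wedge V(1)$. So it is $K$-locally trivial, and $\cB$ does not detect $\theta_s$.
\end{proof}

\begin{kor}\label{single}
Let $p\ge29$ be a prime and $m=(2p+1)(2p-2)-5$. Then no list $\cB$, of any length, detects all non-zero elements of $\pi^S_m$.
\end{kor}
\begin{proof}
The number $m$ is the degree of $\theta_5$, so Theorem \ref{optimal} excludes $k\le1$. Let $k\ge2$. Since $MSO_{(3)}$ has only even cells, there is a map $MSO_{(3)}\to MU_{(3)}$ which preserves the unit. So the $3$-primary part of the image of $\partial_\cB$ lies in $F^2\pi^S_m$. But $m\equiv3$ modulo $4$, and hence $\pi^S_m$ contains a $3$-primary element with non-zero $e$-invariant \cite{Ad}. This element does not lie in $F^2\pi^S_m$.
\end{proof}

\end{document}
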